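# Weakly collisional Landau damping from Sobolev to Gevrey-3 regularity for Boltzmann and Landau collisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the non-cutoff Vlasov–Poisson–Boltzmann system and the Vlasov–Poisson–Landau system on $\mathbb T^3\times\mathbb R^3$ with collision frequency $\nu\ll1$. For $0\le\theta\le\frac13$ we prove global stability of the Maxwellian, Landau damping and enhanced dissipation for Gevrey-$1/\theta$ perturbations of size $\epsilon_0\nu^{\frac{1-3\theta}{(1+2s)(1-\theta)}}$. In the critical class Gevrey-3 this size is independent of $\nu$.

## 1. Introduction

Let $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, with normalized measure. We consider
$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=\nu Q(F,F)$$
with the self-consistent field $E$ and one of two collision operators.

* **(B)** The Boltzmann operator with kernel $|v-v_*|^\gamma b(\cos\vartheta)$. Here $b(\cos\vartheta)\sin\vartheta\sim\vartheta^{-1-2s}$ on its support $(0,\pi/2]$, $0<s<1$, and $\max\{-3,-\frac32-2s\}<\gamma<-2s$.
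* **(L)** The Landau–Coulomb operator. In this case we set $s=1$ and $\gamma=-3$.

Write $F=\mu+\sqrt\mu f$ with $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. Put $\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g)$ and $Lf=-\Gamma(\sqrt\mu,f)-\Gamma(f,\sqrt\mu)$. Then
$$(\partial_t+v\cdot\nabla_x+\nu L)f-E\cdot v\sqrt\mu=-E\cdot(\nabla_v-\tfrac v2)f+\nu\Gamma(f,f),\tag{1.1}$$
where $E=-\nabla\phi$ and $-\Delta\phi=\rho:=\int\sqrt\mu f\,dv$. We normalize the conserved quantities by
$$\iint\sqrt\mu f=0,\qquad\iint v\sqrt\mu f=0,\qquad\iint|v|^2\sqrt\mu f+\int|E|^2=0.\tag{1.2}$$
We write $f_k$ for the Fourier modes in $x$, $f_{\ne}=f-f_0$, $\|\cdot\|$ for the $L^2_{x,v}$ norm, and $\langle\nabla\rangle=\langle\nabla_{x,v}\rangle$. Set
$$\kappa=\frac1{1+2s},\qquad T=\nu^{-\kappa},\qquad \Theta=\frac{1-3\theta}{1-\theta}.$$

### Previous results

For (B), Lei, Liu, Xiao and Zhao [LLXZ] treat data of size $\nu^\kappa$ with eleven derivatives and an exponential weight. They obtain the enhanced dissipation rate $\exp(-c(\nu^\kappa t)^{s/(s+|\gamma|)})$ and suggest that it is optimal. I know of no result for larger data.

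For (L), Chaturvedi, Luk and Nguyen [CLN] treat Sobolev data of size $\nu^{1/3}$. Zhao and Zi [ZZ] show that this exponent is sharp. Bedrossian, Zhao and Zi [BZZ2] treat data of size independent of $\nu$ for $\theta>\frac12$, with Gevrey bounds up to time $\nu^{-1/2}$. They conjecture that $\theta>\frac13$ suffices and pose the endpoint $\theta=\frac13$ as a further problem.

For Fokker–Planck collisions, Gevrey thresholds are obtained in [BZZ1, Lu]. The exponent $\Theta/3$ appears in [BZZ1]. Without collisions, nonlinear Landau damping is due to Mouhot and Villani [MV], and the endpoint $\theta=\frac13$ to Ionescu, Pausader, Wang and Widmayer [IPWW].

### Main result

**Theorem.** *Assume (B) or (L). Fix $\theta\in[0,\frac13]$, $\lambda>\lambda'>0$, $N\ge6$, an integer $m\ge18$, and $q\ge0$. There are $\epsilon_0,\nu_0,c,C>0$ with the following property. Let $0<\nu\le\nu_0$, and let the real function $f_{\rm in}$ satisfy (1.2) and*
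$$\epsilon:=\|\langle\nabla\rangle^Ne^{\lambda\langle\nabla\rangle^\theta}f_{\rm in}\|+\|\langle v\rangle^me^{q\langle v\rangle}f_{\rm in}\|_{H^3_{x,v}}\le\epsilon_0\,\nu^{\kappa\Theta}.$$
*Then (1.1) has a global solution, unique in the class of Lemma 2, and for all $t\ge0$:*

1. *$\|\langle\nabla\rangle^Ne^{\lambda'\langle\nabla\rangle^\theta}[f(t,x+tv,v)]\|\le C\epsilon$ and $|\rho_k(t)|\le C\epsilon\langle k,kt\rangle^{-N}e^{-\lambda'\langle k,kt\rangle^\theta}$.*
2. *$\|f_{\ne}(t)\|\le C\epsilon\langle\nu^\kappa t\rangle^{-m(1+2s)/|\gamma|}$ and $\|f(t)\|\le C\epsilon\langle\nu t\rangle^{-m/|\gamma+2s|}$.*
3. *If $q>0$, then*
$$\|f_{\ne}(t)\|\le C\epsilon\exp\big(-c(\nu^\kappa t)^{\frac{1+2s}{1+2s+|\gamma|}}\big),\qquad\|f(t)\|\le C\epsilon\exp\big(-c(\nu t)^{\frac1{1+|\gamma+2s|}}\big).$$

The following points are new.

* For (B), every $\theta>0$ allows data larger than in [LLXZ] by a power of $\nu^{-1}$. At $\theta=\frac13$ the size is independent of $\nu$.
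* For (L), the case $\theta=\frac13$, $q=0$ extends the stability theorem of [BZZ2] to the conjectured range and to the endpoint. The Gevrey bounds hold for all time. The thresholds for $0<\theta<\frac13$ are also new.
* At $\theta=0$ we need six derivatives rather than eleven, lose none of them, and need no exponential weight. The exponent $\frac{1+2s}{1+2s+|\gamma|}$ exceeds $\frac s{s+|\gamma|}$, so the rate in [LLXZ] is not optimal.

Decay of derivatives follows by interpolating statement 1 with statement 2 or 3. No instability result is claimed.

### Method

We use an energy estimate with a frequency weight in place of a Volterra equation for $\rho$. Galilean invariance and a windowed Fourier transform let the weight pass through $Q$, using only the standard unweighted collision estimates. The weight distinguishes resonant from non-resonant modes, but only at velocity frequencies below $T^{s/10}$. At those frequencies collisions are too weak to exploit the imbalance.

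Several ingredients come from earlier work. The idea of an imbalanced weight is from [BM]. The function $\Lambda$ below is adapted from [IPWW], and the bounded multiplier $\mathfrak g$ is in the spirit of [WZ]. We also use Guo's factor $e^{\phi/2}$ [G2], the vector fields of [CLN], and the exchange of moments for decay from [SG].

Implicit constants never depend on $\nu$, $\epsilon$ or $t$.

## 2. The collision operator

Let $|\cdot|_2$ and $\langle\cdot,\cdot\rangle$ be the norm and inner product of $L^2_v$. Let $P$ be the orthogonal projection onto $\ker L=\operatorname{span}\{1,v,|v|^2\}\sqrt\mu$.

Let $D$ be the completion of $C_c^\infty$ in the following norm, and let $D'$ be its dual. In case (B),
$$|u|_D^2=|\langle v\rangle^{\frac\gamma2+s}u|_2^2+\iint_{\mathsf d\le1}(\langle v\rangle\langle v'\rangle)^{\frac{\gamma+2s+1}2}\frac{|u(v)-u(v')|^2}{\mathsf d(v,v')^{3+2s}}\,dv\,dv',$$
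where $\mathsf d^2=|v-v'|^2+\frac14(|v|^2-|v'|^2)^2$. In case (L),
$$|u|_D^2=\int\langle v\rangle^{-3}(|\nabla u|^2+|v\wedge\nabla u|^2)+\langle v\rangle^{-1}|u|^2\,dv.$$
We use three estimates:
$$|\langle v\rangle^{\gamma/2}u|_{H^s}+|\langle v\rangle^{\gamma/2+s}u|_2\lesssim|u|_D\lesssim|u|_{H^s},\tag{2.1}$$
$$\langle Lu,u\rangle\ge c|u|_D^2-C|Pu|_2^2,\tag{2.2}$$
$$|\Gamma(u_1,u_2)|_{D'}\lesssim\min\big\{|u_1|_2|u_2|_D+|u_1|_D|u_2|_2,\ |u_1|_D|u_2|_{H^1},\ |u_1|_{H^1}|u_2|_D\big\}.\tag{2.3}$$

In case (B) these follow from Theorems 1.1 and 1.2 and Proposition 2.2 of [AMUXY], since $\gamma+2s<0$. The norm used there is equivalent to ours, which is that of [GS]. Indeed both squared norms are equivalent to $\langle Lu,u\rangle+|\langle v\rangle^{\gamma/2+s}u|_2^2$.

In case (L), (2.1) is clear and (2.2) is proved in [G1]. For (2.3), let $\mathsf A(z)=|z|^{-1}(I-z\otimes z/|z|^2)$ and $\psi=\sqrt\mu u_1$. Then
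$$\langle\Gamma(u_1,u_2),u_3\rangle=-\int\big[(\mathsf A*\psi)(\nabla-\tfrac v2)u_2-(\operatorname{div}\mathsf A*\psi)u_2\big]\cdot(\nabla+\tfrac v2)\bar u_3.$$
Split the convolutions at $|z|=1$. For any vector $X$ this gives
$$(\mathsf A*|\psi|)X\cdot\bar X\lesssim|\mu^{1/4}u_1|_2\langle v\rangle^{-3}(|X|^2+|v\wedge X|^2).$$
It also gives $|\operatorname{div}\mathsf A*\psi|\lesssim|\mu^{1/4}u_1|_2(\langle v\rangle^{-2}+\langle v\rangle^{-3}\psi_1)$ for some $\psi_1$ with $|\psi_1|_{L^3}\le1$. Since $|\langle v\rangle^{-3/2}u|_{L^6}\lesssim|u|_D$, we obtain $|\Gamma(u_1,u_2)|_{D'}\lesssim|\mu^{1/4}u_1|_2|u_2|_D$. This implies (2.3).

Let $\tau_au=u(\cdot+a)$. For $z,a\in\mathbb C^3$ put $\sigma_\pm=e^{\pm z\cdot v}\mu^{1/2}(v+a)$ and
$$\Gamma_{z,a}(u_1,u_2)=\sigma_-^{-1}Q(\sigma_-u_1,\sigma_-u_2),\qquad L_{z,a}u=-\Gamma_{z,a}(\sigma_+,u)-\Gamma_{z,a}(u,\sigma_+).$$
Since $Q$ commutes with translations, for real $a$ the operator $V=e^{z\cdot v}\tau_a$ satisfies
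$$V\Gamma(u_1,u_2)=\Gamma_{z,a}(Vu_1,Vu_2),\qquad VLu=L_{z,a}Vu.\tag{2.4}$$

**Lemma 1.**

*(a) Multiplication by a bounded Lipschitz function is bounded on $D$. So is composition with a bi-Lipschitz diffeomorphism $\Phi$ such that $\Phi(v)-v$ is bounded and $|\Phi(v)|^2-|v|^2$ is Lipschitz.*

*(b) The operators $\Gamma_{z,a}$ and $L_{z,a}$ are entire in $(z,a)$. Locally uniformly in $(z,a)$, $\Gamma_{z,a}$ satisfies (2.3) and $L_{z,a}:D\to D'$ is bounded.*

*Proof.* (a) The map $\Phi$ is bi-Lipschitz for $\mathsf d$, its Jacobian is comparable to $1$, and $\langle\Phi(v)\rangle\sim\langle v\rangle$.

In case (B), change variables in the double integral. The pairs with $\mathsf d\sim1$, and the commutator with a Lipschitz multiplier, are controlled by the first term of the norm. This uses $|\{v':\mathsf d(v,v')\le y\}|\lesssim y^3/\langle v\rangle$ for $y\lesssim1$.

In case (L), $\langle v\rangle^{-2}(|\nabla u|^2+|v\wedge\nabla u|^2)$ is the squared gradient in the metric $|dv|^2+(v\cdot dv)^2$. The chain and product rules give the claim.

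(b) We have $\sigma_-=c_0e^{iy\cdot v}\tau_{a'}\sqrt\mu$ with $y,a'$ real and $c_0,y,a'$ locally bounded. So $\Gamma_{z,a}$ is $c_0$ times the conjugate of $\Gamma$ by a translation and a modulation. These operations and their inverses are bounded on $L^2$, $H^1$ and $D$. Also $\sigma_+$ is entire with values in $H^1$. This gives the bounds. Holomorphy is clear on test functions and extends by density. ∎

## 3. Local theory and moments

Let $j=\int v\sqrt\mu f\,dv$, so that $\Delta\partial_t\phi=\nabla\cdot j$. The function $g=e^{\phi/2}f$ solves
$$(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v+\nu L)g=\tfrac12(\partial_t\phi)g+e^{\phi/2}E\cdot v\sqrt\mu+\nu\Gamma(f,g).\tag{3.1}$$
We may decrease $q$, keeping it positive if it was positive. By Lemma 1(b) we may therefore assume that $\operatorname{Re}\langle L_{z,0}u,u\rangle$ obeys the lower bound (2.2) for $|z|\le2q$.

With $Z=(\nabla_x,\nabla_v+t\nabla_x)$, define
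$$\mathcal H[f]=\sum_{z=\pm qe_1,\pm qe_2,\pm qe_3}\ \sum_{|\alpha|\le3,\,|\beta|\le m}\|e^{z\cdot v}v^\beta Z^\alpha f\|^2.$$
Define $\mathcal H_D$ in the same way, using the norm $\|\cdot\|_D$ of $L^2_xD$. Put $\mathsf e=\sum_{|\alpha|\le3}\|Z^\alpha(\rho,j_{\ne})\|_{L^2_x}$. Integration by parts in $v$ gives $\mathsf e\lesssim\mathcal H[f]^{1/2}$.

**Lemma 2.** *There are constants $0<\varepsilon_1<\varepsilon_2$, independent of $\nu\in(0,1]$, with the following properties.*

*(a) While $\mathcal H[f]\le\varepsilon_2^2$, there is a functional $\mathcal H\sim\mathcal H[f]$ such that*
$$\dot{\mathcal H}+c\nu\mathcal H_D[f]\lesssim\mathsf e\,(\mathcal H^{1/2}+\langle t\rangle\mathcal H)+\nu\sum_{|\alpha|\le3}\|\mu^{1/4}Z^\alpha g\|^2.\tag{3.2}$$

*(b) If $\mathcal H[f](t_0)\le\varepsilon_1^2$, there is a unique solution on an interval $[t_0,t_1]$ with $\mathcal H[f]$ continuous and $\sup\mathcal H[f]+\nu\int\mathcal H_D[f]\le\varepsilon_2^2$. The length $t_1-t_0$ is bounded below when $t_0$ is bounded. The solution depends continuously on the data in $L^2$, and $H^\infty$ regularity persists.*

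*Proof.* (a) By the product rule, $\mathcal H[f]\sim\mathcal H[g]$ and $\mathcal H_D[f]\sim\mathcal H_D[g]$. Differentiating (2.4) in $z$ and $a$ gives Leibniz rules for $e^{z\cdot v}v^\beta Z^\alpha$. By Cauchy's estimates, the operators that appear obey the bounds of Lemma 1(b).

Apply $e^{z\cdot v}v^\beta Z^\alpha$ to (3.1) and take the $L^2$ energy. The commutators with $L$ involve only smaller multi-indices. They are absorbed if the energies are summed with coefficients $c_1^{|\alpha|+|\beta|}$, with $c_1$ small. This sum is $\mathcal H$. The projection in (2.2) produces the last term of (3.2).

In each term coming from $\Gamma$, one factor carries at most one derivative, and we put it in $L^\infty_x$. These terms are $O(\nu\mathcal H^{1/2}\mathcal H_D)$ and are absorbed.

The operator $E\cdot\nabla_v$ is skew. In its commutators write $\nabla_v=(\nabla_v+t\nabla_x)-t\nabla_x$, and use $H^2_x\subset L^\infty_x$ and $H^1_x\subset L^4_x$. These commutators and the remaining field terms give the first term on the right of (3.2).

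(b) We use the usual iteration, starting from $f^0=0$:
$$\big(\partial_t+v\cdot\nabla_x+E^n\cdot(\nabla_v-\tfrac v2)+\nu L\big)f^{n+1}=E^n\cdot v\sqrt\mu+\nu\Gamma(f^n,f^n).$$
After conjugation by $e^{\phi^n/2}$, this linear problem is solvable in $L^\infty_tL^2\cap L^2_{t,x}D$ by (2.2) and J.-L. Lions' theorem. Mollifiers and velocity cutoffs converge strongly on $D$ by Lemma 1(a), which gives the energy identity and uniqueness. The commutations above are justified by difference quotients in $x$, $a$ and $z\in i\mathbb R^3$, followed by analytic continuation in $z$.

Each iterate satisfies $\partial_t\rho^n+\nabla\cdot j^n=0$. The estimate in (a) therefore bounds the iterates on a short time interval.

We estimate differences in $L^\infty_tL^2\cap\nu^{-1/2}L^2_{t,x}D$. The collision terms have Lipschitz constant $O(\varepsilon_2)$. The field terms are controlled by $\|(\nabla_v-\frac v2)f^n\|_{L^\infty_xL^2_v}\lesssim\langle t\rangle\varepsilon_2$ and the shortness of the interval. This gives convergence, uniqueness and continuous dependence.

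Finally, repeat (a) with $z=0$, $\beta=0$ and $|\alpha|\le n$, inductively in $n\ge4$. Collision terms with a factor of order $n$ are absorbed as before. All other terms are handled by the bounds at order $n-1$ and Gronwall's lemma. ∎

## 4. A windowed transform and the linear estimate

Fix a real, even Gevrey-2 function $\chi$ supported in $|a|<\delta$, with $\int\chi^2=1$. The number $\delta$ is chosen in Lemma 4. For a window $\psi$ define
$$W_\psi u(\xi)=(2\pi)^{-3/2}\int\psi(a)e^{-ia\cdot\xi}\tau_au\,da=\hat\psi(\xi-D_v)u,\qquad D_v=-i\nabla_v,$$
and put $W=W_\chi$. For $X\in\{L^2_v,D,D'\}$, Plancherel's theorem gives $\int|Wu|_X^2\,d\xi\sim|u|_X^2$, with equality for $L^2_v$.

For a function $u(t,x,v)$ we write
$$\zeta=(k,\eta),\qquad\xi=\eta-kt,\qquad\zeta_l=(l,lt),\qquad Wu(\zeta)=Wu_k(\xi).$$
The measure $d\zeta$ includes summation over $k$. Direct computation gives
$$(\partial_t+ik\cdot v)[Wu(\zeta)]=W[(\partial_t+v\cdot\nabla_x)u](\zeta),\qquad W[\varphi(x)u](\zeta)=\sum_l\varphi_lWu(\zeta-\zeta_l).\tag{4.1}$$

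Let $\mathsf k(\eta)$ denote any kernel of the form $Ce^{-c|\eta|^{1/2}}$. Put
$$[u]_X=\mathsf k*_\eta|Wu|_X,\qquad\|u\|_{\omega,X}=\big\|\omega\,|Wu|_X\big\|_{L^2(d\zeta)}.$$
We omit $X$ when $X=L^2_v$.

Every weight $\omega$ below satisfies $\omega(k,\eta+\eta')\lesssim e^{C|\eta'|^{2/5}}\omega(k,\eta)$. Hence
$$\|\omega[u]_X\|_{L^2(d\zeta)}\lesssim\|u\|_{\omega,X},\qquad \|u\|_\omega\sim\|\omega(-i\nabla_{x,v})[u(x+tv,v)]\|.$$

**Lemma 3.** *For every compactly supported Gevrey-2 window $\psi$ we have $|W_\psi u|_X\lesssim[u]_X$. Moreover,*
$$|\nabla_vWu|_2\lesssim\langle\xi\rangle[u],\qquad[u]_D\lesssim\langle\xi\rangle^s[u],\tag{4.2}$$
$$|PWu|_2\lesssim\min\{\langle\xi\rangle^{-2}[u],\ \mathsf k(\xi)|u_k|_D\},\tag{4.3}$$
$$|W\Gamma(u_1,u_2)|_{D'}\lesssim[u_1]*_\zeta[u_2]_D+[u_1]_D*_\zeta[u_2].\tag{4.4}$$

*Proof.* Insert $1=\int\chi(a-y)^2dy$ in the definition of $W_\psi$. With $\psi_y=\chi\,\psi(\cdot+y)$ we get
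$$W_\psi u(\xi)=(2\pi)^{-3/2}\int e^{-iy\cdot\xi}\tau_y(\hat\psi_y*Wu)(\xi)\,dy.$$
Here $y$ ranges over a bounded set and $|\hat\psi_y|\le\mathsf k$. This proves the first claim.

The identity $\nabla_vWu=i\xi Wu-W_{\nabla\chi}u$, together with (2.1) and interpolation, gives (4.2).

For $e\in\ker L$, $\langle Wu,e\rangle$ is the Fourier transform of $\chi(a)\langle u_k,\tau_{-a}e\rangle$. Two integrations by parts in $a$ give the first bound in (4.3). The second bound holds because $\langle u_k,\tau_{-a}e\rangle$ extends to an entire function of $a$ that is locally $O(|u_k|_D)$.

For (4.4), take $\psi=1$ on $\operatorname{supp}\chi$. By (2.4),
$$\chi(a)\tau_a\Gamma(u_1,u_2)=(\chi(a)\Gamma_{0,a})\big(\psi(a)\tau_au_1,\psi(a)\tau_au_2\big).$$
By Lemma 1(b) and Cauchy's estimates, the Fourier transform of $a\mapsto\chi(a)\Gamma_{0,a}$ satisfies (2.3) with constant $\mathsf k$. Now take Fourier transforms in $(x,a)$. ∎

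Write $\hat k=k/|k|$, $\hat0=0$, and $\langle\xi\rangle_R=(R^2+|\xi|^2)^{1/2}$. For fixed $k$, call a weight $A(t,\eta)$ *admissible* if
$$A^2=A_1^2\exp(\hat k\cdot\xi/\langle\xi\rangle_R),$$
where $A_1$ is locally Lipschitz, nonincreasing in $t$, and satisfies
$$|\log A_1(t,\eta)-\log A_1(t,\eta')|\le R^{-2}\min\{|\eta-\eta'|,|\eta-\eta'|^{2/5}\}.\tag{4.5}$$
Regard $A^2$ as a function of $\xi$ and set $\mathfrak m=A^2*|\hat\chi|^2$. Then
$$\int A^2\langle Wu_1,Wu_2\rangle\,d\eta=\langle u_1,\mathfrak m(D_v)u_2\rangle.$$
Define
$$B_ku=\mathfrak m(D_v)u+\frac{\mathfrak m(0)}{|k|^2}\langle u,\sqrt\mu\rangle\sqrt\mu,\qquad\mathcal C_k=\int(-\partial_tA^2)|Wu|_2^2\,d\eta.$$
Here and in the next lemma, terms containing $|k|^{-2}$ are omitted when $k=0$.

**Lemma 4.** *There are $\delta$ and $R$, depending only on $Q$, such that the following holds for small $\nu$. If $A$ is admissible and*
$$(\partial_t+ik\cdot v+\nu L)u+i|k|^{-2}\langle u,\sqrt\mu\rangle\,k\cdot v\sqrt\mu=S,$$
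*then*
$$\frac d{dt}\langle u,B_ku\rangle+\frac14\mathcal C_k+c\nu\int A^2|Wu|_D^2\,d\eta\le2\operatorname{Re}\langle S,B_ku\rangle+C\nu\mathbf 1_{k=0}A(t,0)^2|u|_D^2.$$

*Proof.* **Collisions.** Fix a Gevrey-2 cutoff $\psi$ equal to $1$ on the unit ball, and set $\Psi(a)=\psi(a/\delta)(L_{0,a}-L)$. By (2.4),
$$WLu=LWu+(2\pi)^{-3/2}\hat\Psi*Wu.$$
The family $\delta^{-1}(L_{0,\delta a}-L)$ is entire in $a$ and locally bounded, uniformly in $\delta\le1$. Hence
$$\|\hat\Psi(\eta)\|_{D\to D'}\le C\delta^4e^{-c|\delta\eta|^{1/2}},$$
with $c,C$ independent of $\delta$.

If $R\ge1/\delta$, then $A(\eta+\eta')\le e^{1+|\delta\eta'|^{2/5}}A(\eta)$. By Young's inequality, the convolution term contributes at most $C\delta\int A^2|Wu|_D^2$. We fix $\delta$ so small that (2.2) gives
$$\operatorname{Re}\langle Lu,B_ku\rangle\ge\int A^2\big(c|Wu|_D^2-C|PWu|_2^2\big)\,d\eta.$$

For $k=0$, the second bound in (4.3) finishes the proof. For $k\ne0$ we have
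$$-\partial_tA^2\ge|k|R^2\langle\xi\rangle_R^{-3}A^2,\tag{4.6}$$
so the first bound in (4.3) gives $\nu\int A^2|PWu|_2^2\le C_R\nu\,\mathcal C_k$.

**The field.** Let $\varrho=\langle u,\sqrt\mu\rangle$ and $v_\parallel=\hat k\cdot v$. Use (4.1) and
$$\dot\varrho=-i|k|\langle u,v_\parallel\sqrt\mu\rangle+\langle S,\sqrt\mu\rangle.$$
The part of $\frac d{dt}\langle u,B_ku\rangle$ that involves neither $L$ nor $S$ is then $-\mathcal C_k+I$, where
$$I=\frac{|\varrho|^2}{|k|^2}\frac{d}{dt}\mathfrak m(0)+2\operatorname{Re}\Big(-\frac{i\varrho}{|k|}\big\langle(\mathfrak m(D_v)-\mathfrak m(0))v_\parallel\sqrt\mu,\,u\big\rangle\Big).$$

Normalize $A_1(t,kt)=1$ at the time considered. Put $\mathfrak n=(R^3\langle\cdot\rangle_R^{-3}A^2)*|\hat\chi|^2$ and $U=\mathfrak n(D_v)^{1/2}u$. By (4.6), $\mathcal C_k\ge|k||U|_2^2/R$.

The function $|\hat\chi|^2$ is even and has mass one. So (4.5) gives, with $\varpi=e^{3|\xi|^{2/5}}$ and constants independent of $R$,
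$$|\mathfrak m-1-\hat k\cdot\xi/R|\lesssim R^{-2}\varpi,\qquad|\mathfrak n-1|\lesssim R^{-1}\varpi,\qquad\mathfrak n\gtrsim\varpi^{-1},\qquad\tfrac d{dt}\mathfrak m(0)\le CR^{-2}|k|.$$

The functions $h_0=\sqrt\mu$ and $h_2=(v_\parallel^2-1)\sqrt{\mu/2}$ are orthonormal, and
$$\hat k\cdot D_v(v_\parallel\sqrt\mu)=-\tfrac i2(h_0-\sqrt2h_2).$$
Their Fourier transforms have Gaussian decay, which absorbs any power of $\varpi$. With $U_i=\langle U,h_i\rangle$ we obtain
$$R|k|\,I\le-|U_0|^2+\sqrt2|U_0||U_2|+CR^{-1}|U|_2^2\le(\tfrac12+CR^{-1})|U|_2^2.$$
For $R$ large this gives $I\le\frac23\mathcal C_k$. Finally take $\nu$ small. ∎

## 5. The weight

Let $M=0$ if $\theta=0$, and $M=10/s$ if $\theta>0$. Put
$$N_*=N+4M,\qquad h=T^{s/10},\qquad\lambda_1=(\lambda-\lambda')/3,\qquad r=r(\zeta)=(K^2+|\zeta|^2)^{1/2}.$$
The constant $K\ge R$ will be large, and we assume $\nu$ is so small that $h\ge K$.

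We work on a finite time interval $[0,t_*]$. To keep all quantities finite we use $r_n=\min(r,n)$ with $n\ge K+4t_*^{3/2}$. No constant will depend on $n$ or $t_*$.

**Gevrey part.** Set $\Omega=r_n^\theta$ and
$$\Lambda=\Omega\big[\lambda'+\lambda_1(1+t)^{-1}+\lambda_1(1+tr_n^{\theta-1})^{-1/2}\big].$$
As a function of $r>0$ this satisfies $0\le r\partial_r\Lambda\le\frac23\Lambda$. Consequently
$$\Lambda(x+y)-\Lambda(x)\le\Lambda(y)\,\frac{(x+y)^{2/3}-x^{2/3}}{y^{2/3}}.$$
So $\Lambda$ is subadditive, and
$$\Lambda(x+y)\le\Lambda(x)+\tfrac34\Lambda(y)\qquad\text{for }y\le2x.\tag{5.1}$$

**Bounded part.** With $y_l=\eta-lt$, set
$$\mathfrak g_l=\hat l\cdot\Big(\frac\eta{r(l,\eta)}-\frac{y_l}{\langle y_l\rangle_R}\Big),\qquad\mathfrak g=\mathfrak g_k+K^{-1}\sum_l\langle k-l\rangle^{-5}\mathfrak g_l.$$
Then $|\mathfrak g|\lesssim1$ and
$$\partial_t\mathfrak g\gtrsim\mathfrak c(\zeta):=\sum_l|l|\,r(\zeta-\zeta_l)^{-8}.$$
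Note that $\mathfrak c(\zeta)\lesssim\langle k\rangle$ and $\mathfrak c(\zeta+\zeta')\lesssim r(\zeta')^8\mathfrak c(\zeta)$.

**Echo part.** Let $H(x)=\min(1,x_+)$. For $l\ne0$ set
$$\ell_l=\log_+\frac{\min(t,T)^{1-\Theta}}{K|l|^2},\qquad\psi_l=\Big(1-\frac{4(|y_l|+|k-l|)}t\Big)_+,$$
and define
$$p_0=\sum_{l\ne0}\ell_l\psi_l\,H\Big(1-\frac{\hat l\cdot y_l}h\Big),\qquad p=\sum_{l\ne0}\ell_l\psi_l\,H\Big(1-\frac{\hat l\cdot y_l}h-\mathbf 1_{k=l}\Big(1-\frac{|y_l|}h\Big)_+\Big).$$
Both functions vanish when $\theta=0$.

The weights are
$$A=r^{N_*}e^{\Lambda-p-\mathfrak g/2},\qquad A_0=r^{N_*}e^{\Lambda-p_0-\mathfrak g/2},\qquad w=r^Me^{3\Lambda/4},\qquad w_1=r^{M+5}w.$$

**Lemma 5.** *For $K$ large the following hold.*

*(a) $A$ is admissible for every $k$, and $-\partial_t\log A\gtrsim\langle t\rangle^{-2}\Omega+\mathfrak c$.*

*(b) $r^{N+3M}e^\Lambda\lesssim A_0\le A\lesssim r^{N_*}e^\Lambda$. In particular $w_1\lesssim A_0^{5/6}$ and $r^6w\lesssim A_0$. At the points $\zeta_l$ we have $A\sim r^{N_*}e^\Lambda$, and $A_0=e^{-\ell_l}A$ if $l\ne0$.*

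*(c) On $\mathcal S=\{A\ne A_0\}$ we have $k\ne0$, $|\xi|\le\min(h,t/4)$ and $A\le\min(t,T)A_0$.*

*(d) If $r(\zeta'')\le2r(\zeta')$, then $A_0(\zeta'+\zeta'')\lesssim A_0(\zeta')w(\zeta'')$.*

*(e) If $\zeta=\zeta'+\zeta_l$ with $l\ne0$ and $r(\zeta')\ge2r(\zeta_l)$, then*
$$\langle\xi\rangle|A(\zeta)-A(\zeta')|\lesssim|l|\langle t\rangle^{2+M}e^{\Lambda(\zeta_l)}\Omega(\zeta')A(\zeta').$$

*Proof.* The summands of $p_0$ have disjoint supports, and so do those of $p$. On the $l$-th support,
$$t\ge K|l|^2,\qquad\tfrac34|l|t\le r\le4|l|t\le n,\qquad|\xi|\le t^2.\tag{5.2}$$
For $t\ge K$ put $h_t=\min(t,h)\ge K$. Then
$$0\le p\le p_0\le\log\min(t,T),\qquad p_0\le M\log h_t.$$
Both functions are Lipschitz in $\eta$ with constant $6Mh_t^{-1}\log h_t$. The function $p_0$ has the same Lipschitz bound in $k$.

(a) We first check (4.5). Let $x=|\eta-\eta'|$. The increments of $\log r$, $\Lambda$ and $p$ are bounded, respectively, by
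$$\log(1+x/K),\qquad\lambda\min(K^{-2/3}x,x^{1/3}),\qquad M\log h_t\,\min(1,6x/h_t).$$
The increments of $\hat k\cdot\eta/r$ and of $\mathfrak g-\mathfrak g_k$ are $O(\min(1,x/K))$. Each of these bounds is $o(1)\min(x,x^{2/5})$ as $K\to\infty$. This gives (4.5).

We now check monotonicity. The factors $\ell_l$ and $H(\cdots)$ in $p$ are nondecreasing in $t$, because $\partial_t(-\hat l\cdot y_l)=|l|\ge\big|\partial_t|y_l|\big|$. Hence $\partial_tp\ge-5\ell_l|l|/t$ on the $l$-th support.

On that support put $X=t^\theta|l|^{\theta-1}$. Then
$$X=(t^{1-\Theta}/|l|^2)^{(1-\theta)/2}\ge(Ke^{\ell_l})^{1/3}.$$
By (5.2), the last term of $\Lambda$ decreases at the rate
$$\tfrac12\lambda_1r^{2\theta-1}(1+tr^{\theta-1})^{-3/2}\ge c\lambda_1X^{1/2}|l|/t,$$
with an absolute constant $c$. For large $K$ this exceeds $5\ell_l|l|/t$. The middle term of $\Lambda$ and the function $\mathfrak g$ then give the stated lower bound.

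(b) and (c) follow from the definitions. We use $p(\zeta_l)=0$, $p_0(\zeta_l)=\ell_l$, and the bound $e^{p_0}\lesssim r^M$, which follows from (5.2).

(d) By concavity of the logarithm,
$$|p_0(\zeta'+\zeta'')-p_0(\zeta')|\le M\log h_t\,\min(1,12|\zeta''|/h_t)\le M\log(1+12|\zeta''|).$$
Combine this with (5.1).

(e) The points $\zeta$ and $\zeta'$ have the same $\xi$. Also $r(\zeta)\sim r(\zeta')$ and $\langle\xi\rangle\lesssim\langle t\rangle r$. Let $\Delta$ denote the difference of the values at $\zeta$ and $\zeta'$. Then
$$\langle\xi\rangle(|\Delta\log r|+|\Delta\Lambda|)\lesssim|l|\langle t\rangle^2\Omega.$$
By (5.2), $\langle\xi\rangle|\Delta p|\lesssim\mathbf 1_{\theta>0}\langle t\rangle^3$.

For $\mathfrak g$, compare $\mathfrak g_i(\eta)$ with $\mathfrak g_{i-l}(\eta-lt)$, for $i\in\mathbb Z^3$. Both contain the same vector $y=\eta-it$. The inequality $\big|\frac a{|a|}-\frac b{|b|}\big|\le\frac{2|a-b|}{|b|}$ gives
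$$|\hat i-\widehat{i-l}|\lesssim\frac{|l|}{\langle i\rangle},\qquad\Big|\frac\eta{r(i,\eta)}-\frac y{\langle y\rangle_R}\Big|\lesssim\frac{\langle i\rangle\langle t\rangle}{\langle y\rangle},\qquad\Big|\frac\eta{r(i,\eta)}-\frac{\eta-lt}{r(i-l,\eta-lt)}\Big|\lesssim\frac{|l|\langle t\rangle^2}{\langle y\rangle}.$$
So the two values differ by $O(\min\{1,|l|\langle t\rangle^2/\langle y\rangle\})$. Since $\langle\xi\rangle\le\langle y\rangle+|k-i|t$, summation against $\langle k-i\rangle^{-5}$ gives $\langle\xi\rangle|\Delta\mathfrak g|\lesssim|l|\langle t\rangle^2$.

Finally, $e^{|\Delta\log A|}\lesssim e^{\Lambda(\zeta_l)}$, with an extra factor $\langle t\rangle$ if $\theta>0$. The claim follows from $|e^x-1|\le|x|e^{|x|}$. ∎

## 6. The bootstrap and low-order estimates

Assume for now that $f_{\rm in}\in H^\infty$. This is automatic when $\theta>0$. With $B_k$ built from the weight $A$ of Section 5, define
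$$\mathcal E=\sum_k\langle g_k,B_kg_k\rangle\sim\|g\|_A^2,\qquad\mathcal D=\|g\|_{A,D}^2,\qquad\mathcal C=\int(\langle t\rangle^{-2}\Omega+\mathfrak c)A^2|Wg|_2^2\,d\zeta.$$
For functions of $x$ set
$$\|\varphi\|_{(i)}^2=\sum_l\langle l\rangle^iA(\zeta_l)^2|\varphi_l|^2,\qquad i=0,1.$$
By Lemma 5(b) and the subadditivity of $\Lambda$, both are algebra norms, uniformly in $t$.

Let $C_*$ be a large constant and put $\bar\epsilon=C_*\epsilon$. Suppose that on an initial time interval
$$\mathcal E(t)+\nu\int_0^t\mathcal D\le\bar\epsilon^2,\qquad\mathcal H[f]\le\varepsilon_1^2,\qquad\|\rho\|_{(0)}\le1.\tag{6.1}$$
We take $C_*\epsilon_0$ small. Implicit constants do not depend on $C_*$.

### Moments

For $e\in\ker L$ we have $\langle g_k,e\rangle=\int\langle Wg_k,We\rangle\,d\xi$ and $|We|_2\le\mathsf k$. Since $\mathfrak c\gtrsim|k|\langle\xi\rangle^{-8}$, it follows that
$$\|\langle g,e\rangle\|_{(0)}^2\lesssim\|g\|_A^2,\qquad\|\langle g_{\ne},e\rangle\|_{(1)}^2\lesssim\mathcal C.\tag{6.2}$$
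The first bound also justifies the equivalence $\mathcal E\sim\|g\|_A^2$.

Now $f=g+\varphi g$, where $\varphi=e^{-\phi/2}-1$ satisfies $\|\varphi\|_{(1)}\lesssim\|\rho\|_{(0)}$. Hence
$$\|\langle f,e\rangle\|_{(0)}\lesssim\mathcal E^{1/2},\qquad\|\langle f_{\ne},e\rangle\|_{(1)}\lesssim\mathcal C^{1/2}+\bar\epsilon\|\rho\|_{(0)}.$$
Take $e=\sqrt\mu$ first and absorb the last term. We obtain
$$\|(\rho,j)\|_{(0)}^2\lesssim\mathcal E,\qquad\|(\rho,j_{\ne})\|_{(1)}^2\lesssim\mathcal C.\tag{6.3}$$

Let $\omega$ be $A_0$ or $\mathfrak c^{1/2}A_0$. By (4.1), Lemma 5(b,d) and Young's inequality,
$$\|\varphi g\|_{\omega,X}\lesssim\|\varphi\|_{(0)}\|g\|_{\omega,X}+\|\omega(\zeta_l)\varphi_l\|_{\ell^2}\|g\|_{A_0,X}.\tag{6.4}$$
Therefore, for both $u=f$ and $u=g$,
$$\|u\|_{A_0}^2\lesssim\mathcal E,\qquad\|u\|_{A_0,D}^2\lesssim\mathcal D,\qquad\|u\|_{\mathfrak c^{1/2}A_0}^2\lesssim\mathcal C.\tag{6.5}$$

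By (6.3), $\mathsf e\lesssim\bar\epsilon\langle t\rangle^{-3}$. The last term of (3.2) is $O(\nu\mathcal D)$. Gronwall's lemma gives
$$\|\langle v\rangle^me^{q|v|/2}f\|^2\lesssim\mathcal H[f]\lesssim\bar\epsilon^2.\tag{6.6}$$

### Enhanced dissipation

**Lemma 6.** *Under (6.1), statements 2 and 3 of the Theorem hold with $\bar\epsilon$ in place of $\epsilon$. Moreover $\nu\int_0^t\|f\|_D^2\lesssim\epsilon^2$.*

*Proof.* Let $B_k^\flat$ be the operator of Lemma 4 for $A_1=1$. It is bounded on $L^2$ and $H^{\pm2}$, and also on $D$ by Plancherel's theorem for $W$. For this weight, $\mathcal C_k\gtrsim|u|_{H^{-2}}^2$ when $k\ne0$.

Put $d(v)=\nu^\kappa\langle v\rangle^{\gamma\kappa}$ and $\Sigma_ku(v)=u(v+d(v)\hat k)$. The operators $\Sigma_k$ and $\Sigma_k^*$ are uniformly bounded on $L^2$ and $H^{\pm2}$. By Lemma 1(a) they are also uniformly bounded on $D$.

We claim that
$$\int d^{-2s}|\Sigma_ku-u|^2\,dv\lesssim|u|_{H^s}^2.$$
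For $s=1$, integrate $\nabla u$ along the segment. For $s<1$, insert $u(v')$ and average over $|v'-v|\le d(v)$; both resulting terms are bounded by the Gagliardo seminorm. This proves the claim.

Apply the claim to $\langle v\rangle^{\gamma/2}u$. Since $d^{1+2s}=\nu\langle v\rangle^\gamma$, (2.1) gives
$$\int d\,|\Sigma_ku-u|^2\,dv\lesssim\nu|u|_D^2.$$

Set $J_k=|k|^{-1}\operatorname{Im}\langle\Sigma_kf_k,f_k\rangle$. Free transport contributes to $\dot J_k$ exactly
$$-\operatorname{Re}\int d\,(\Sigma_kf_k)\bar f_k\,dv\le-\tfrac12|d^{1/2}f_k|_2^2+C\nu|f_k|_D^2.$$
The other linear terms contribute $O(\nu|f_k|_D^2+|f_k|_{H^{-2}}^2)$.

For a small constant $c_2$, let
$$\mathcal L=\sum_{k\ne0}\big(\langle f_k,B_k^\flat f_k\rangle+c_2J_k\big)\sim\|f_{\ne}\|^2.$$
Lemma 4 gives
$$\dot{\mathcal L}+c\big(\|f_{\ne}\|_{L^2_xH^{-2}_v}^2+\nu\|f_{\ne}\|_D^2+\|d^{1/2}f_{\ne}\|^2\big)\le\sum_{k\ne0}|\langle S_k,\tilde B_kf_k\rangle|.$$
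Here $S$ is the right side of (1.1), and the operators $\tilde B_k$ are uniformly bounded on $L^2$, $H^{-2}$ and $D$. We estimate the three parts of $S$.

First, $\Gamma(f,f)_{\ne}=(\Gamma(f_{\ne},f)+\Gamma(f_0,f_{\ne}))_{\ne}$. So
$$\|\Gamma(f,f)_{\ne}\|_{L^2_xD'}\lesssim\bar\epsilon\|f_{\ne}\|_D+\mathcal D^{1/2}\|f_{\ne}\|.$$

Second, (6.6) gives
$$\|E\cdot(\nabla_v-\tfrac v2)f_0\|_{L^2_xH^2_v}\lesssim\bar\epsilon\|f_{\ne}\|_{L^2_xH^{-2}_v}.$$

Third, interpolation with (6.3) and (6.6) gives
$$\|E\|_{L^\infty}\lesssim\|\rho\|_{H^1}\lesssim\|f_{\ne}\|^{1/3}(\bar\epsilon\langle t\rangle^{-6})^{2/3},\qquad\|(\nabla_v-\tfrac v2)f_{\ne}\|\lesssim\langle t\rangle\|f_{\ne}\|^{2/3}\bar\epsilon^{1/3}.$$
Hence
$$\|E\cdot(\nabla_v-\tfrac v2)f_{\ne}\|\lesssim\bar\epsilon\langle t\rangle^{-3}\|f_{\ne}\|.\tag{6.7}$$

Let $\mathsf b=C(\langle t\rangle^{-3}+\nu\mathcal D)$, so that $\int\mathsf b\,dt\lesssim1$. The three estimates give
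$$\dot{\mathcal L}+c\nu\|f_{\ne}\|_D^2+c\nu^\kappa\|\langle v\rangle^{\gamma\kappa/2}f_{\ne}\|^2\le\mathsf b\,\mathcal L.\tag{6.8}$$

For the zero mode, (1.2) gives $|Pf_0|_2\lesssim\|E\|^2\lesssim\bar\epsilon\|f_{\ne}\|_D$. Add the $L^2$ estimate for $f_0$ to (6.8), using (2.2), (2.3) and (6.7). For $\mathcal L_1=\mathcal L+|f_0|_2^2\sim\|f\|^2$ we get
$$\dot{\mathcal L}_1+c\nu\|f\|_D^2\le C\mathsf b\,\mathcal L_1.\tag{6.9}$$
This proves the integral bound.

Both (6.8) and (6.9) imply an inequality of the form
$$\dot Y+c\omega\|\langle v\rangle^{-a/2}u\|^2\le C\mathsf bY,\qquad Y\sim\|u\|^2.$$
The parameters are $(u,\omega,a)=(f_{\ne},\nu^\kappa,|\gamma|\kappa)$ and $(f,\nu,|\gamma+2s|)$ respectively.

By (6.6) and Hölder's inequality, $\|\langle v\rangle^{-a/2}u\|^2\gtrsim Y(Y/\bar\epsilon^2)^{a/(2m)}$. Hence $Y\lesssim\bar\epsilon^2\langle\omega t\rangle^{-2m/a}$, which is statement 2.

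If $q>0$, split instead at $\langle v\rangle=V$. This gives $Y(t)\lesssim\bar\epsilon^2(e^{-c\omega tV^{-a}}+e^{-qV})$ for every $V\ge1$. The choice $V=\langle\omega t\rangle^{1/(1+a)}$ gives statement 3. ∎

Since $m\ge18$, Lemma 6 gives
$$\|g_{\ne}\|\lesssim\|f_{\ne}\|+\|\phi\|_{L^\infty}\|f\|\lesssim\|f_{\ne}\|\lesssim\bar\epsilon\langle t/T\rangle^{-6}.$$
Interpolate with (6.5), using $w_1\lesssim A_0^{5/6}$. For $u\in\{f,g\}$ we obtain
$$\|u_0\|_{w_1}\lesssim\bar\epsilon,\qquad\|u_{\ne}\|_{w_1}\lesssim\bar\epsilon\langle t/T\rangle^{-1}.\tag{6.10}$$

## 7. The top-order estimate

**Proposition 7.** *Under (6.1),*
$$\dot{\mathcal E}+c(\mathcal C+\nu\mathcal D)\le C\nu\|f\|_D^2+CC_*\epsilon_0(\mathcal C+\nu\mathcal D).$$

*Proof.* Let $\varrho=\langle g,\sqrt\mu\rangle=e^{\phi/2}\rho$ and $\tilde E=\nabla\Delta^{-1}\varrho_{\ne}$. By (3.1), Lemma 4 applies to each $g_k$ with source
$$S=-E\cdot\nabla_vg+\tfrac12(\partial_t\phi)g+(e^{\phi/2}E-\tilde E)\cdot v\sqrt\mu+\nu\Gamma(f,g).$$
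The zero-mode error in Lemma 4 is $O(\nu\|f\|_D^2)$. It remains to bound $\operatorname{Re}\sum_k\langle S_k,B_kg_k\rangle$.

**Step 1: terms involving only moments.** We have
$$\|(e^{\phi/2}E-\tilde E)\cdot v\sqrt\mu\|_A\lesssim\|\rho\|_{(0)}^2\lesssim\mathcal C.$$
The rank-one part of $B_k$ sees only
$$\langle S,\sqrt\mu\rangle=\tfrac12\big(\varrho\,\partial_t\phi-E\cdot\langle g,v\sqrt\mu\rangle\big).$$
By (6.2), (6.3) and the algebra property, both contributions are $O(\bar\epsilon\,\mathcal C)$.

**Step 2: reduction of the field terms.** For $l\ne0$ put $a_l=|\rho_l|+|j_l|$, so that $|E_l|+|\partial_t\phi_l|\le a_l/|l|$. Write $\zeta'=(k',\eta')=\zeta-\zeta_l$. Since $E$ is real and $\nabla_v$ is skew,
$$\operatorname{Re}\sum_l\int A(\zeta)A(\zeta')\langle E_l\cdot\nabla_vWg(\zeta'),Wg(\zeta)\rangle\,d\zeta=0.$$
By (4.1) and (4.2), the first two terms of $S$ therefore contribute at most a constant times
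$$\sum_{l\ne0}\frac{a_l}{|l|}\int\Big(\langle\xi\rangle|A(\zeta)-A(\zeta')|+A(\zeta')\Big)[g](\zeta')\,A(\zeta)|Wg(\zeta)|_2\,d\zeta.$$

By (6.3), $\sum_la_le^{\Lambda(\zeta_l)}\lesssim\bar\epsilon\langle t\rangle^{-N_*}$. In the region $r(\zeta')\ge2r(\zeta_l)$, Lemma 5(e) then gives the bound
$$C\bar\epsilon\langle t\rangle^{2+M-N_*}\|g\|_{\Omega^{1/2}A}^2\lesssim\bar\epsilon\,\mathcal C.$$
In the region $r(\zeta')<2r(\zeta_l)$ we have $\langle\xi\rangle\lesssim|l|\langle t\rangle^2$. So the terms containing $A(\zeta')$ obey the same bound there. What remains is
$$\mathcal R=\sum_{l\ne0}\frac{a_l}{|l|}\int_{r(\zeta')<2r(\zeta_l)}\langle\xi\rangle A(\zeta)[g](\zeta')\,A(\zeta)|Wg(\zeta)|_2\,d\zeta.$$

**Step 3: plasma echoes.** We claim that, in this integral,
$$\langle\xi\rangle A(\zeta)\lesssim A(\zeta_l)\,(r^{-4}w_1)(\zeta')\,\big(\mathbf 1_{k'=0}+\langle t\rangle e^{-\ell_l}\mathbf 1_{k'\ne0}\big).\tag{7.1}$$

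If $k'=0$, then $\xi=\eta'$, and (7.1) follows from Lemma 5(b) and (5.1).

Suppose $k'\ne0$. If $\zeta\in\mathcal S$, then $|\eta'-k't|\le t/4$, so $r(\zeta')\ge3t/4$. By Lemma 5(c), in all cases $A(\zeta)\lesssim r(\zeta')^MA_0(\zeta)$. By Lemma 5(b,d), $A_0(\zeta)\lesssim e^{-\ell_l}A(\zeta_l)w(\zeta')$. Since $\langle\xi\rangle\lesssim\langle t\rangle r(\zeta')$, this proves (7.1).

Apply the Cauchy–Schwarz inequality in $(l,\zeta)$ with the weight $|l|\,r(\zeta')^{-8}$, whose sum over $l$ is $\mathfrak c(\zeta)$. We get
$$\mathcal R\lesssim\mathcal C^{1/2}\Big(\sum_{l\ne0}|l|A(\zeta_l)^2a_l^2\cdot\frac{\|g_0\|_{w_1}^2+\langle t\rangle^2e^{-2\ell_l}\|g_{\ne}\|_{w_1}^2}{|l|^4}\Big)^{1/2}.$$
By (6.10), the hypothesis $\epsilon\le\epsilon_0T^{-\Theta}$, and the definition of $\ell_l$,
$$\langle t\rangle\|g_{\ne}\|_{w_1}\lesssim\bar\epsilon\min(\langle t\rangle,T)\le C_*\epsilon_0\min(\langle t\rangle,T)^{1-\Theta}\lesssim C_*\epsilon_0|l|^2e^{\ell_l}.$$
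Together with (6.3), this gives $\mathcal R\lesssim C_*\epsilon_0\,\mathcal C$. This is the only place where the factor $\nu^{\kappa\Theta}$ in the hypothesis is used.

**Step 4: collisions outside $\mathcal S$.** Here $A=A_0$. The Cauchy–Schwarz inequality in the six variables $\zeta$ gives
$$\|w[u]_X\|_{L^1}\lesssim\|u\|_{r^4w,X}\lesssim\|u\|_{A_0,X}.$$
By (4.4), Lemma 5(d), Young's inequality and (6.5),
$$\|\Gamma(f,g)\|_{A_0,D'}\lesssim\mathcal E^{1/2}\mathcal D^{1/2}.$$
So this region contributes $O(\bar\epsilon\nu\mathcal D)$.

**Step 5: collisions on $\mathcal S$.** The set $\mathcal S$ is empty if $\theta=0$, so we may assume $M\ge10$.

In (4.4) write $\zeta=\zeta'+\zeta''$ with $r(\zeta'')\le r(\zeta')$. Let $(u',u'')$ be the corresponding ordering of $(f,g)$. Since $|\xi'+\xi''|=|\xi|\le h$, we have $\langle\xi'\rangle\lesssim h\langle\xi''\rangle$.

Exactly one input carries a $D$ norm. By (4.2), replacing it by an $L^2_v$ norm costs at most $Ch\langle\xi''\rangle^s$. Replacing the $D$ norm of the test function $Wg(\zeta)$ costs at most $Ch$.

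By Lemma 5(c,d), and since $\mathfrak c\gtrsim h^{-8}$ on $\mathcal S$,
$$A(\zeta)\lesssim TA_0(\zeta')w(\zeta''),\qquad1\lesssim h^8r(\zeta'')^4\,\mathfrak c(\zeta)^{1/2}\mathfrak c(\zeta')^{1/2}.$$
By Young's inequality and (6.5), the contribution of $\mathcal S$ is at most
$$C\nu Th^{10}\,\mathcal C\sum_{u''\in\{f,g\}}\big\|r^4w\langle\xi\rangle^s[u'']\big\|_{L^1}.$$
Since $r^9w\le w_1$, (6.10) bounds each $L^1$ norm by
$$C\big(\|u_0''\|_{w_1}+\langle t\rangle^s\|u''_{\ne}\|_{w_1}\big)\lesssim\bar\epsilon\,T^s.$$
Finally, $\nu T^{1+s}h^{10}=\nu T^{1+2s}=1$. So the contribution of $\mathcal S$ is $O(\bar\epsilon\,\mathcal C)$. ∎

## 8. Proof of the Theorem

The constants are chosen in the order $\delta$, $R$, $K$, $\nu_0$, $C_*$, $\epsilon_0$.

At $t=0$ we have
$$A=A_0\lesssim\langle\zeta\rangle^Ne^{\lambda\langle\zeta\rangle^\theta}.$$
Applying (6.4) to $(e^{\phi/2}-1)f_{\rm in}$ gives $\mathcal E(0)\lesssim\epsilon^2$. Also $\mathcal H[f](0)+\|\rho(0)\|_{(0)}^2\lesssim\epsilon^2$. So (6.1) holds initially, with strict inequalities, if $C_*$ is large and $\epsilon_0$ is small.

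As long as (6.1) holds and $C_*\epsilon_0$ is small, Proposition 7 and Lemma 6 give
$$\mathcal E(t)+\nu\int_0^t\mathcal D\le C_1\epsilon^2,$$
with $C_1$ independent of $C_*$. Take $C_*^2\ge2C_1$. This bound, (6.3) and (6.6) strictly improve all three inequalities in (6.1). By continuity and Lemma 2(b), the solution exists and satisfies (6.1) on $[0,t_*]$.

By (6.3), (6.5) and Lemma 5(b), statement 1 holds on $[0,t_*]$ with $r_n^\theta$ in the exponent. Let $n\to\infty$ and then $t_*\to\infty$. Statements 2 and 3 follow from Lemma 6.

It remains to remove the assumption $f_{\rm in}\in H^\infty$ when $\theta=0$. Mollify the data, and restore (1.2) by adding an $x$-independent element of $\ker L$, which tends to zero with the mollification parameter. By Lemma 2(b), the corresponding solutions converge in $L^2$ on bounded time intervals. All the bounds pass to the limit by Fatou's lemma. ∎
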